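\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Note}{Note}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\tr}{\mathrm{tr}\,}

\begin{document}
\title{A Landau--Ginzburg mirror for instanton moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the moduli space of framed rank $r$ sheaves on the plane with $c_2=n$. We give a family of smooth affine varieties of the same dimension as $X$, with an explicit potential, and prove that its Gauss--Manin connection is the equivariant quantum connection of $X$. The isomorphism takes stable envelopes to explicit logarithmic forms. In particular, every solution of the quantum differential equation is an Euler integral.
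\end{abstract}

\section{Introduction}
\subsection{}
Counts of rational curves in a symplectic resolution are governed by its quantum differential and difference equations. For Nakajima varieties these equations were computed in terms of quantum groups \cite{MO,OS}. Kononov and Smirnov \cite{KS1,KS2} began a search for a purely geometric description. They work with the monodromy and with fixed loci of finite cyclic groups, and their main example is the Hilbert scheme of points in $\C^2$.

Mirror symmetry predicts a geometric description of another kind: the differential equation should be the Gauss--Manin connection of a family of varieties with a potential. Theorems of this type are known for toric and flag varieties, see for instance \cite{Gi,Ri,LT}. For a resolved Coulomb branch, Aganagic proposed that the mirror is a multiplicative Coulomb branch \cite{Ag,ADLSZ}. For quivers of finite type, the quantum connection is a trigonometric KZ connection \cite{Da}. The prediction then comes down to the integral formulas of Schechtman and Varchenko \cite{SV,MV} and to a theorem of Gaitsgory on the Gaiotto--Witten potential \cite{Ga,GW,BDF}.

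Instanton moduli spaces are resolved Coulomb branches of affine type \cite{NT}. Their K\"ahler parameter is not the position of a marked point, so the KZ theory does not apply to it. In this paper we prove the mirror theorem for these spaces, in every rank and for every instanton number.

\subsection{}
Let $X=M(r,n)$ be the moduli space of framed torsion free sheaves on $\mathbb{P}^2$ of rank $r$ with $c_2=n$. It carries an action of a torus $\mathsf{T}$ with equivariant parameters $t_1,t_2,a_1,\dots,a_r$. Let $Q(z)$ be the operator of quantum multiplication by $c_1(\mathcal{O}(1))$, normalized as in (\ref{MO}) below. We put
$$
\hbar=t_1+t_2,\qquad N=rn,\qquad \cZ=\{z\in\C^\times: z^k\ne1 \text{ for } 1\le k\le n\}.
$$

Let $V_c=\C^n$, where the \emph{color} $c\in\{1,\dots,r\}$ is read modulo $r$. Set $z_r=z$, and $z_c=1$ for $c<r$. Consider invertible maps $A_c:V_c\to V_c$ and $B_c:V_c\to V_{c+1}$, vectors $p_c\in V_c$ and covectors $q_c\in V_c^*$, such that
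\begin{equation}\label{chain}
A_{c+1}B_c-z_cB_cA_c+p_{c+1}q_c=0 .
\end{equation}
Let $Y_z$ be the quotient of the set of such data by $\prod GL(V_c)$. With the convention $a_{r+1}=a_1-t_1$, the potential is
\begin{align}\label{pot}
W={}&\sum_{c<r}q_cp_c+q_r(1-A_r)p_r+\sum_{c=1}^r(a_{c+1}-a_c)\log\det A_c\\
&-\hbar\log\prod_{c=1}^r\det(A_cB_c)+na_1\log z .\nonumber
\end{align}
Let $H^k(Y_z,W)$ be the cohomology of algebraic forms on $Y_z$ with the differential $d+dW\wedge$. Parameters are called \emph{very general} if they avoid a countable union of proper analytic subsets.

\begin{Theorem}\label{main}
{\it Let $t_1,t_2,a_1,\dots,a_r$ be very general.
\begin{enumerate}
\item For $z\in\cZ$, the variety $Y_z$ is smooth and affine of dimension $2N=\dim X$, and $H^k(Y_z,W)=0$ for $k\neq 2N$.
\item There is an isomorphism of algebraic connections on $\cZ$
$$
\Big(H^\bullet_{\mathsf{T}}(X),\ z\frac{d}{dz}+Q(z)\Big)\ \cong\ \Big(H^{2N}(Y_z,W),\ \text{Gauss--Manin}\Big).
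$$
\item It takes the stable envelope $\Stab_-(\lambda)$ to the unique class whose integral over the fibers of the map to the spectra of $A_1,\dots,A_r$ is the class of $\Phi\,\omega_\lambda$. Here $\Phi$ and $\omega_\lambda$ are given by (\ref{Phi}) and (\ref{omega}).
\end{enumerate}}
\end{Theorem}

\subsection{}
The proof unwinds the cyclic quiver into the quiver $A_\infty$. In Section \ref{sA} we write $Q(z)$ in the stable basis of an arbitrary chamber. The basis is labeled by partitions with $n$ boxes of each content modulo $r$. These also label the fixed points of one of the components, studied in \cite{KS1}, of the $\Z/r$-fixed locus in $\mathrm{Hilb}^N(\C^2)$.

In Section \ref{sB} we sum the Schechtman--Varchenko forms of $\mathfrak{gl}_\infty$ over all lifts of the variables to $A_\infty$. Theorem \ref{flat}, the main new step, says that these sums satisfy the quantum differential equation. In Section \ref{sC} we show that they form a basis of the image of compactly supported cohomology. This follows ideas used for KZ equations in \cite{FSV,Lo,BBM}. In Section \ref{sD} we identify this image with the cohomology of $Y_z$, by a local reduction to Gaitsgory's theorem. Section \ref{sE} contains applications.

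A different model for $X$, of Hori--Vafa type, was considered in \cite{BSTV}; it leads to Mellin--Barnes integrals. Our Euler integrals are what one expects as the $q\to1$ limit of the 3d mirror symmetry proposed in \cite{AO}, but we do not use that duality. We treat only the differential equation, and only for very general parameters.

\section{The quantum connection in stable bases}\label{sA}
\subsection{}
Let $\Lambda$ be the ring of symmetric functions. For $k>0$, let $\alpha^c_{-k}$ be multiplication by the $k$-th power sum in the $c$-th factor of $\Lambda^{\otimes r}$. Let $\alpha^c_k$ be its adjoint, and put $\beta_k=\sum_c\alpha^c_k$.

The stable envelope of the framing torus identifies the localized cohomology of $X$ with the degree $n$ part of $\Lambda^{\otimes r}$. By \cite[chapter ``Quantum multiplication for $\mathcal M(r,n)$'']{MO}, quantum multiplication by $c_1(\mathcal O(1))$ is given, up to a scalar operator, by
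\begin{align}\label{MO}
Q(z)={}&\frac12\sum_{c}\sum_{k,l>0}\big(t_2\,\alpha^c_{-k}\alpha^c_{-l}\alpha^c_{k+l}-t_1\,\alpha^c_{-k-l}\alpha^c_k\alpha^c_l\big)
+\sum_c\sum_{k>0}\Big(a_c+\frac{1-k}{2}\hbar\Big)\alpha^c_{-k}\alpha^c_k\nonumber\\
&-\hbar\sum_{k>0}k\Big(\sum_{c<c'}\alpha^{c'}_{-k}\alpha^c_k+\frac{z^k}{1-z^k}\,\beta_{-k}\beta_k\Big).
\end{align}
Here the creation operators are rescaled by $t_1$, and $z$ includes the sign modification of \cite{MO}. Adding a scalar operator to $Q$ amounts to adding a function of $z$ to $W$.

\subsection{}
Let $\mathcal F$ be the charge zero semi-infinite wedge space on vectors $v_m$, $m\in\Z$. It has a basis $|\lambda\rangle$ labeled by partitions, and in $|\varnothing\rangle$ the occupied sites are $m\le0$. The matrix units $E_{m,m'}$ act on $\mathcal F$, and $f_i=E_{i+1,i}$ adds a box of content $i$. We write
$$
m=r(j(m)-1)+c(m),\qquad 1\le c(m)\le r .
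$$

Let $\mathcal P$ be the set of partitions with $n$ boxes of each content modulo $r$. Separating the sites by color identifies $\lambda\in\mathcal P$ with its $r$-quotient $(\lambda^1,\dots,\lambda^r)$, which has total size $n$. Under this identification
$$
|\lambda\rangle=\pm\, s_{\lambda^1}\otimes\dots\otimes s_{\lambda^r},\qquad \alpha^c_k=\sum_{c(m)=c}E_{m-rk,m}.
$$

Let $\cont(\mu)$ be the sum of the contents of $\mu$. Put $t=(t_2-t_1)/2$ and
$$
\epsilon(m)=a_{c(m)}+t\,j(m),\qquad d_\lambda=\sum_c\big(a_c|\lambda^c|+t\,\cont(\lambda^c)\big).
$$
Moving a particle from $m$ to $m+r$ increases $d_\lambda$ by $\epsilon(m)$. Let $R_k(\lambda)$ be the number of empty sites $m$ such that $m+rk$ is occupied. It is the number of hooks of length $k$ in the quotient. For $k>0$ and $m\ne m'$ put
$$
T_k(m',m)=E_{m'+rk,m'}E_{m,m+rk}.
$$
This operator changes $d_\lambda$ by $k(\epsilon(m')-\epsilon(m))$, and its transpose is $T_k(m,m')$. Finally, let $\mathsf D$ be the diagonal matrix with entries
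\begin{equation}\label{diag}
\mathsf D_\lambda=d_\lambda+\frac{n\hbar}{2}-\hbar\sum_{k>0}\psi_kR_k(\lambda),\qquad \psi_k=\frac k2\,\frac{1+z^k}{1-z^k}.
\end{equation}

\subsection{}
Let $\mathsf A=\ker\hbar\subset\mathsf T$. A generic $\sigma\in\mathrm{Lie}_{\mathbb R}(\mathsf A)$ defines a stable basis $\Stab_\sigma(\lambda)$. Let $Q_\sigma$ be the matrix of $Q$ in this basis. We use the following facts from \cite[Chapters 3, 4]{MO}.
\begin{enumerate}
\item[(a)] The bases $\Stab_\sigma$ and $\Stab_{-\sigma}$ are dual, up to a common sign. The entries of $Q_\sigma$ are linear forms in the equivariant parameters, by properness and degree.
\item[(b)] If the $(\mu,\lambda)$ entry of $Q_\sigma(0)$ is nonzero and $\mu\ne\lambda$, then $d_\mu>d_\lambda$ at $\sigma$. This is the support condition; it fixes our sign convention for $\sigma$.
\item[(c)] The transition matrix between adjacent chambers is $1+\hbar\rho+O(\hbar^2)$ with $\rho$ symmetric. Indeed, up to sign it is the Gram matrix of a stable basis of the fixed locus of the wall.
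\item[(d)] For a suitable polarization, the vectors $|\lambda\rangle$ form the stable basis of some chamber $\sigma_0$. This follows from the triangle lemma, because the stable basis of the Hilbert scheme consists of Schur functions \cite{Sh}.
\end{enumerate}
Write $m'\succ m$ if $\epsilon(m')>\epsilon(m)$ at $\sigma$. The bracket $[\,\cdot\,]$ equals $1$ if the statement inside holds and $0$ otherwise.

\begin{Proposition}\label{Aside}
{\it For every generic $\sigma$,
\begin{equation}\label{Qs}
Q_\sigma=\mathsf D-\hbar\sum_{k>0}\sum_{m\ne m'}k\Big(\frac{z^k}{1-z^k}+[m'\succ m]\Big)T_k(m',m).
\end{equation}}
\end{Proposition}
\begin{proof}
We first expand (\ref{MO}) in the basis $|\lambda\rangle$. The cut-and-join operator acts on $s_\mu$ by $\cont(\mu)$. Hence the $c$-th summand in the first line of (\ref{MO}) is $a_c|\mu|-t_1\cont(\mu)+\hbar\mathsf H$, where
$$
2\mathsf H=\sum_{k,l}\alpha_{-k}\alpha_{-l}\alpha_{k+l}+\sum_k(1-k)\alpha_{-k}\alpha_k .
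$$
Restrict to $M\gg0$ variables. Put $\theta_i=x_i\partial_{x_i}$ and $c_{ij}=(x_i+x_j)/(x_i-x_j)$. Comparing the two sides on power sums gives
$$
2\mathsf H+(M-1)\deg=\sum_{i<j}c_{ij}(\theta_i-\theta_j).
$$
The leading monomial shows that the diagonal entry of $\mathsf H$ is $-\mathsf n(\mu)$, where $\mathsf n(\mu)=\sum(i-1)\mu_i$. Conjugation by the Vandermonde determinant turns the right side into a constant plus $\sum_{i<j}\big(c_{ij}(\theta_i-\theta_j)-c_{ij}^2\big)$. For $u>v$, the $(i,j)$ term sends $\langle u,v\rangle=x_i^ux_j^v-x_i^vx_j^u$ to
$$
(u-v-1)\langle u,v\rangle-2\sum_{0<k<u-v}k\,\langle u-k,v+k\rangle .
$$
So the off-diagonal part of $\mathsf H$ is $-\sum k\,T_k(m',m)$, summed over $k>0$ and $m'<m$ of color $c$.

Next, $\beta_{-k}\beta_k=R_k+\sum_{m\ne m'}T_k(m',m)$, and the sum of all hook lengths is
$$
\sum_k kR_k(\lambda)=\sum_c\big(|\lambda^c|+2\mathsf n(\lambda^c)+\cont(\lambda^c)\big).
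$$
Collecting terms, we find that $Q_{\sigma_0}$ is the right side of (\ref{Qs}) for the following order: $m'\succ m$ if $c(m')>c(m)$, or if the colors agree and $m'<m$.

At $\hbar=0$ this matrix is $d=\mathrm{diag}(d_\lambda)$. By (c), crossing a wall changes it by $\pm\hbar[d,\rho]+O(\hbar^2)$, and by (a) the error term is zero. Thus $Q_\sigma-Q_{\sigma_0}$ is antisymmetric and independent of $z$. Changing the order $\succ$ changes the right side of (\ref{Qs}) by a matrix of the same kind. So the difference of the two sides of (\ref{Qs}) is antisymmetric and independent of $z$. At $z=0$ it is triangular by (b). Therefore it vanishes.
\end{proof}

From now on we take $\sigma$ with $a_1<\dots<a_r<a_1+t$, so that $\succ$ is the usual order on $\Z$. We write $Q_+$ and $\Stab_\pm$ for $Q_\sigma$ and $\Stab_{\pm\sigma}$.

\section{Weight forms}\label{sB}
\subsection{}
We begin with the weight functions of $\mathfrak{gl}_\infty$, following \cite{SV}. Let $C_{i,i'}$ be the Cartan matrix of type $A_\infty$. Fix a finite set $I$, a map $\iota:I\to\Z$ and variables $y_b$, $b\in I$. For $S\subset I$ define
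$$
f_S=\sum\frac{f_{\iota(b_s)}\cdots f_{\iota(b_1)}}{(y_{b_2}-y_{b_1})\cdots(y_{b_s}-y_{b_{s-1}})},\quad
F_S=\sum\frac{f_{\iota(b_s)}\cdots f_{\iota(b_1)}|\varnothing\rangle}{(y_{b_1}-1)(y_{b_2}-y_{b_1})\cdots(y_{b_s}-y_{b_{s-1}})},
$$
with sums over all orderings $b_1,\dots,b_s$ of $S$. We call the factors in the denominators \emph{links}.

We call $S$ a \emph{chain on $[m,m')$} if $\iota$ maps it bijectively onto $\{m,\dots,m'-1\}$. In this case let $\varphi_S=\prod(y_{b_{l+1}}-y_{b_l})^{-1}$, for the ordering by increasing $\iota$. We also put
$$
H_S=\sum_{b\in S}\Big(\frac{\delta_{\iota(b),0}}{y_b-1}-\sum_{b'\in I\setminus S}\frac{C_{\iota(b),\iota(b')}}{y_b-y_{b'}}\Big).
$$

\begin{Lemma}\label{sv}
{\it 1) If $S$ is a chain on $[m,m')$, then $f_S=\varphi_SE_{m',m}$. For any other nonempty $S$ we have $f_S=0$.

2) For $m<m'$ we have $E_{m,m'}F_I=\sum_S\varphi_SH_SF_{I\setminus S}$, with the sum over the chains on $[m,m')$.}
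\end{Lemma}
\begin{proof}
1) Let $g_S(u)$ be given by the formula for $F_S$, without $|\varnothing\rangle$ and with $y_{b_1}-u$ in place of $y_{b_1}-1$. The partial fraction identity for shuffles says that the coproduct of $g_S(u)$ is $\sum g_{S'}(u)\otimes g_{S\setminus S'}(u)$. The coefficient of $u^{-1}$ at infinity is $-f_S$, which is therefore primitive. Thus $f_S$ lies in $\mathfrak{gl}_\infty$, and we compute it in the vector representation.

2) Let $m'=m+1$, and commute $E_{m,m+1}$ to the right. Deleting a letter $b$ with $\iota(b)=m$ that stands after $b_1,\dots,b_l$ gives the factor $\delta_{m,0}-\sum_{s\le l}C_{m,\iota(b_s)}$. Inserting $b$ at this place multiplies the rational coefficient by
$$
\frac1{y_b-y_{b_l}}-\frac1{y_b-y_{b_{l+1}}}.
$$
Here $y_{b_0}=1$, and the second term is absent at the last place. Summation by parts in $l$ gives the claim.

For the general case take commuting variables $\eta_b$ with $\eta_b^2=0$, and let $F=\sum_S\eta_SF_S$, where $\eta_S=\prod_{b\in S}\eta_b$. Let $\mathsf N_b$ be the projection onto the monomials containing $\eta_b$. Put
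$$
h_b=\frac{\delta_{\iota(b),0}}{y_b-1}-\sum_{b'\ne b}\frac{C_{\iota(b),\iota(b')}\mathsf N_{b'}}{y_b-y_{b'}},\qquad
\mathcal E_{m,m'}=\sum_{S\text{ chain on }[m,m')}\varphi_S\,\eta_S\,h_S,
$$
with $h_S=\sum_{b\in S}h_b$. We must show that $E_{m,m'}F=\mathcal E_{m,m'}F$.

If $S$ is a chain on $[m,m')$ with last element $s$, and $\iota(b)=m'$, then
$$
[\eta_bh_b,\eta_Sh_S]=\frac{\eta_b\eta_S(h_S+h_b)}{y_b-y_s}.
$$
Thus $[\mathcal E_{m',m'+1},\mathcal E_{m,m'}]=\mathcal E_{m,m'+1}$. The operators $E$ commute with the operators $\mathcal E$, and $[E_{m,m'},E_{m',m'+1}]=E_{m,m'+1}$. The claim follows by induction.
\end{proof}

\begin{Note}\label{coll}
Suppose that the variables in a subset $S$ collide away from $1$. Each summand of $F_I$ has a pole of order at most $|S|-1$. This order is reached only by the orderings in which $S$ is consecutive. So the leading term is obtained by inserting $f_S$ as a single letter.

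Similarly, if the variables in $S$ tend to $1$, the order is at most $|S|$, and the leading term is obtained by putting $F_S$ in place of $|\varnothing\rangle$. The same holds for several disjoint subsets at once, and with the $f_i$ replaced by free generators.

In particular, $F_I$ has poles only at $y_b=y_{b'}$ with $|\iota(b)-\iota(b')|=1$, and at $y_b=1$ with $\iota(b)=0$.
\end{Note}

\subsection{}
Now let $I$ consist of $N$ elements, $n$ of each color. Write $c(b)$ for the color of $b$. In variables $x_b$, define
\begin{align}\label{Phi}
\Phi={}&z^{na_1-\binom n2\hbar}\prod_bx_b^{a_{c(b)+1}-a_{c(b)}-\hbar}\prod_{c(b)=r}(1-x_b)^{\hbar}\\
&\times\prod_{c(b')\equiv c(b)+1}(x_{b'}-z_{c(b)}x_b)^{\hbar}\prod_{c(b')=c(b),\ b'\ne b}(x_b-x_{b'})^{-\hbar}.\nonumber
\end{align}
The last two products are over ordered pairs. For $r=1$ the first of them includes $b=b'$.

Let $\cU=\cU_z\subset(\C^\times)^N$ be the complement of the hypersurfaces in (\ref{Phi}), and let $\cL$ be the connection $d+d\log\Phi$ on $\cU$. A cycle of these hypersurfaces winds at most $n$ times around the quiver. So the intersection lattice of the corresponding projective arrangement is constant for $z\in\cZ$. By \cite{Ra} the family is topologically locally trivial, and the cohomology groups of $\cL$ form local systems on $\cZ$.

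A \emph{lift} is a map $\iota:I\to\Z$ with $\iota(b)\equiv c(b)\bmod r$. It defines coordinates, a point and a vector field:
$$
y_b=z^{-j(\iota(b))}x_b,\qquad P_\iota=\{\text{all }y_b=1\},\qquad
\partial_\iota=z\partial_z+\sum_bj(\iota(b))\,x_b\partial_{x_b}.
$$
Note that $\partial_\iota y_b=0$. If $z$ is not a root of unity, the points $P_\iota$ are distinct. The removed hypersurfaces through $P_\iota$ are then $y_b=y_{b'}$ for $|\iota(b)-\iota(b')|\le1$, and $y_b=1$ for $\iota(b)=0$.

Let $F^\iota$ be the function $F_I$ in the coordinates of $\iota$. Let $dy^\iota=\bigwedge dy_b$, for a fixed order on $I$. We define
\begin{equation}\label{omega}
\omega=\sum_\iota F^\iota\,dy^\iota=\sum_{\lambda\in\mathcal P}\omega_\lambda\,|\lambda\rangle .
\end{equation}
The function $F^\iota$ is nonzero exactly when the values of $\iota$ are the contents of some $\lambda\in\mathcal P$, and then it is proportional to $|\lambda\rangle$. By Note \ref{coll}, each $F^\iota$ is regular on $\cU$. The forms $\omega_\lambda$ are antisymmetric under the group $G=S_n^r$ that permutes variables of the same color.

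Put $\kappa_c=a_{c+1}-a_c$ for $c<r$, and $\kappa_r=a_1-a_r+t$. Let $g(u)=\frac12\frac{u+1}{u-1}$.

\begin{Lemma}\label{der}
{\it For every lift $\iota$,
\begin{align}\label{dlog}
\partial_\iota\log\Phi={}&na_1+\frac{n\hbar}2+\sum_b\kappa_{c(b)}\,j(\iota(b))\\
&-\hbar\sum_{k\ne0}k\Big(\sum_b\delta_{\iota(b)+rk,0}\,g(z^{-k}y_b)+\frac12\sum_{b,b'}C_{\iota(b),\iota(b')+rk}\,g(z^ky_b/y_{b'})\Big).\nonumber
\end{align}
If the values of $\iota$ are the contents of $\lambda$, this function equals $\mathsf D_\lambda$ at $P_\iota$.}
\end{Lemma}
\begin{proof}
Write each difference $x-x'$ in (\ref{Phi}) as $(xx')^{1/2}\big((x/x')^{1/2}-(x'/x)^{1/2}\big)$. The monomials combine to $z^{na_1+n\hbar/2}\prod x_b^{\kappa_{c(b)}}$. Differentiating gives (\ref{dlog}).

Moving a particle from $m$ to $m+r$ adds boxes of contents $m,\dots,m+r-1$. They contribute $\epsilon(m)-a_1$ to the sum in the first line. So the first line equals $d_\lambda+n\hbar/2$.

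Let $n_i$ be the number of boxes of content $i$. At $P_\iota$ the second line equals
$$
-\hbar\sum_{k>0}\psi_k\Big(n_{rk}+n_{-rk}-\sum_{i,i'}C_{i,i'+rk}\,n_in_{i'}\Big).
$$
The occupation numbers of $\lambda$ are $o_m=[m\le0]+n_{m-1}-n_m$. Substituting them in $R_k=\sum_mo_{m+rk}(1-o_m)$ gives the expression in parentheses.
\end{proof}

\subsection{}
\begin{Theorem}\label{flat}
{\it For all parameters and all $z\in\cZ$ there is an identity of forms
\begin{equation}\label{key}
\sum_\iota(\partial_\iota\log\Phi)\,F^\iota\,dy^\iota=Q_+(z)\,\omega .
\end{equation}
Consequently, the Gauss--Manin connection on $H^N(\cU,\cL)$ satisfies
$$
\nabla_{z\partial_z}[\omega]=Q_+(z)[\omega].
$$}
\end{Theorem}
\begin{proof}
The field $\partial_\iota$ lifts $z\partial_z$ and preserves $F^\iota dy^\iota$. So the left side of (\ref{key}) represents $\nabla_{z\partial_z}[\omega]$, and it suffices to prove (\ref{key}). By continuity we may assume that $z$ is not a root of unity.

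\emph{Reduction to leading parts.} A \emph{tree form} is a form $\bigwedge d\log\ell$, taken over $N$ functions $\ell$ of the type $x_b-z^kx_{b'}$ or $x_b-z^k$ which form a spanning tree on $I\cup\{*\}$. Here $*$ stands for the constant $y_*=1$. Each summand of $\omega$ is a tree form, up to sign.

The left side of (\ref{key}) is a linear combination of tree forms too. Indeed, for $k\ne0$ and distinct $b,b'\in I\cup\{*\}$,
$$
g(z^ky_b/y_{b'})=\frac12+\frac{y_{b'}}{z^ky_b-y_{b'}},\qquad (z^k-1)y_{b'}=(z^ky_b-y_{b'})-z^k(y_b-y_{b'}).
$$
The new denominator closes a cycle in the tree, and $y_b-y_{b'}$ is a signed sum of the other links of this cycle. So the numerator $y_{b'}$ is a combination of the edges of the cycle. Canceling any one of these edges leaves a tree.

The functions $\ell$ of a tree form vanish together at a single point $P_\iota$. The coefficient of $dy^\iota$ in this form is homogeneous of degree $-N$ in the coordinates $y_b-1$. At the other points $P_{\iota'}$ its pole has order less than $N$. It is therefore enough to compare the parts of degree $-N$ of both sides at each $P_\iota$. On the right, this part is $Q_+F^\iota dy^\iota$.

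\emph{Leading part of the left side.} By Lemma \ref{der}, the summand $\iota$ contributes $\mathsf DF^\iota dy^\iota$. Any other lift has the form $\iota'(b)=\iota(b)-rk_b$, and its coordinates are $y'_b=z^{k_b}y_b$. Put $k_*=0$. A link between $b$ and $b'$ in $F^{\iota'}$ vanishes at $P_\iota$ only if $k_b=k_{b'}$.

The function $\partial_{\iota'}\log\Phi$ has at most a simple pole at $P_\iota$. So only the orderings with exactly one nonvanishing link contribute. This means that $k_b=k\neq0$ on a nonempty subset $S$, that $k_b=0$ outside $S$, and that $S$ comes last in the ordering. The sum of these terms has leading part
$$
\frac{z^k}{z^k-1}\,f'_S\,F_{I\setminus S}\,dy^\iota ,
$$
where $f'_S$ is formed with the variables $y_b$ and the contents $\iota(b)-rk$. By (\ref{dlog}), the polar part of $\partial_{\iota'}\log\Phi$ at $P_\iota$ is $-\hbar kH_S$.

We sum over $k$ and $S$, and apply both parts of Lemma \ref{sv}. After a shift of $m$ and $m'$ by $rk$, the total contribution of the lifts $\iota'\ne\iota$ is
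$$
\hbar\sum_{k\ne0}\frac{kz^k}{1-z^k}\sum_{m<m'}E_{m',m}E_{m+rk,m'+rk}\,F^\iota dy^\iota .
$$

\emph{Comparison.} On a wedge space,
$$
E_{m',m}E_{m+rk,m'+rk}=-E_{m+rk,m}E_{m',m'+rk}.
$$
For $k>0$ this is $-T_k(m,m')$. For $k=-l<0$ it is $-T_l(m'-rl,m-rl)$, and in this case
$$
\frac{kz^k}{1-z^k}=l\Big(\frac{z^l}{1-z^l}+1\Big).
$$
These are exactly the off-diagonal terms of (\ref{Qs}) for the usual order on $\Z$.
\end{proof}

\section{Cohomology of the arrangement}\label{sC}
\subsection{}
In this section the parameters are very general. Note that $\kappa_1,\dots,\kappa_r,\hbar$ are independent linear functions of them.

We need two facts for a class of arrangements that includes $\cU$ and its strata. Let $\mathcal V\subset(\C^\times)^M$ be the complement of finitely many hypersurfaces $\ell=0$, with $\ell=x_b-ux_{b'}$ or $\ell=x_b-u$, $u\in\C^\times$. Let $\mathsf j$ be the inclusion. Consider the connection
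$$
\cL=d+\sum\mu_b\,d\log x_b+\hbar\sum e_\ell\,d\log\ell ,\qquad e_\ell\in\Z,
$$
where each $\mu_b$ is a nonempty sum of the $\kappa_c$ plus a fixed multiple of $\hbar$.

Let $\cT$ be the span of the tree forms built from these $\ell$. Then $\cT=\bigoplus\cT_P$, over the point strata $P$ in the torus. Here $\cT_P$ is the top degree of the Orlik--Solomon algebra at $P$ \cite{OT}.

\begin{Lemma}\label{van}
{\it 1) Let $\mathcal M$ be a perverse subquotient of $\mathsf j_!\cL[M]$ or $\mathsf j_*\cL[M]$. Then $\mathbb H^k_c(\mathcal M)=\mathbb H^k(\mathcal M)$, and these groups vanish for $k\ne0$.

2) The map $\cT\to H^M(\mathcal V,\cL)$ is an isomorphism.}
\end{Lemma}
\begin{proof}
1) Take a boundary point of $(\mathbb P^1)^M$. Let $S$ be the set of its coordinates equal to $0$, or, if there are none, the set of those equal to $\infty$. Near this point the arrangement is invariant under simultaneous rotation of the coordinates in $S$.

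The monodromy of $\cL$ along these circles is a scalar different from $1$, because $\sum_{b\in S}\mu_b$ involves the $\kappa_c$. Monodromy along a circle action is a natural automorphism, so it acts on $\mathcal M$ by the same scalar. It acts trivially on the cohomology of an invariant neighborhood, so this cohomology vanishes. Hence the extensions of $\mathcal M$ to $(\mathbb P^1)^M$ by $!$ and by $*$ agree. Artin's vanishing theorem finishes the proof.

2) The argument above works outside a locally finite union of hyperplanes in the parameter space, and $\hbar=0$ is not one of them. On the complement, the groups $H^M(\mathcal V,\cL)$ form a holomorphic bundle of rank $|\chi(\mathcal V)|$. Subtori of positive dimension have zero Euler characteristic, so M\"obius inversion gives $|\chi(\mathcal V)|=\sum_P\dim\cT_P$.

At $\hbar=0$ the connection is regular at each $P$. Iterated residues at these points are then functionals on $H^M$, and they separate $\cT$. So the map is an isomorphism at $\hbar=0$, and hence for very general parameters.
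\end{proof}

\subsection{}
We denote the $G$-antisymmetric part by a minus sign, and set
$$
\mathcal K=\mathrm{Im}\big(H^N_c(\cU,\cL)\to H^N(\cU,\cL)\big)^- .
$$

\begin{Theorem}\label{basis}
{\it For $z\in\cZ$, the classes $[\omega_\lambda]$, $\lambda\in\mathcal P$, form a basis of $\mathcal K$.}
\end{Theorem}
\begin{proof}
The spaces $\mathcal K$ form a local system, and the $[\omega_\lambda]$ satisfy a linear differential equation regular on $\cZ$. So it is enough to treat one value of $z$, which we take not to be a root of unity.

\emph{Independence.} By Note \ref{coll} and deletion--restriction, the coefficient of $|\lambda\rangle$ in $F^\iota dy^\iota$ lies in $\cT_{P_\iota}$. Different $\omega_\lambda$ are nonzero and involve different points $P_\iota$. Their classes are independent by Lemma \ref{van}.

\emph{The classes lie in $\mathcal K$.} Compactify $\cU$ by blowing up all flats of the projective arrangement. The residue of $\cL$ on the divisor over a flat is the sum of the exponents of the hyperplanes containing that flat. If the flat misses the torus, the residue involves the $\kappa_c$ and is not an integer. Otherwise it lies in $\hbar\Z$. Let $D$ be the boundary, and let $D_0$ be the union of its components with residue zero.

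Suppose that $F^\iota dy^\iota$ has a pole on the divisor over a flat that meets the torus. Then this flat passes through $P_\iota$, and it is a collision of some subsets of the variables $y_b$. By Note \ref{coll} and Lemma \ref{sv}, there are two possibilities for such a subset $S$.
\begin{itemize}
\item It collides away from $1$ and is a chain. It contributes $\hbar(|S|-1)$ to the residue.
\item It collides at $1$, and its contents are those of a partition. In the notation of Lemma \ref{der}, it contributes $\hbar\big(n_0-\frac12\sum C_{i,i'}n_in_{i'}+|S|\big)$. This equals $\hbar|S|$, because $\sum_m(n_{m-1}-n_m)^2=2n_0$.
\end{itemize}
So the residue is a positive multiple of $\hbar$. Thus $\omega_\lambda$ has no pole on $D_0$, and it is a section of $\Omega^N(\log D)(-D_0)$. The complex $\Omega^\bullet(\log D)(-D_0)$ computes $H_c^\bullet(\cU,\cL)$, since none of its residues is a nonpositive integer \cite{EV}. Hence $[\omega_\lambda]\in\mathcal K$.

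\emph{The classes span $\mathcal K$.} By Lemma \ref{van}, an element of $\mathcal K$ is the class of a unique $\zeta\in\cT^-$. The $N!$ forms given by the orderings of $I$ are a basis of the top Orlik--Solomon space of the arrangement of all hyperplanes $y_b=y_{b'}$ and $y_b=1$. Using antisymmetry, we can therefore write
$$
\zeta=\sum_\iota\sum_{b_1,\dots,b_N}\frac{\chi(f_{\iota(b_N)}\cdots f_{\iota(b_1)})}{(y_{b_1}-1)(y_{b_2}-y_{b_1})\cdots(y_{b_N}-y_{b_{N-1}})}\,dy^\iota ,
$$
where $\chi$ is a linear functional on words in free generators $f_i$. It suffices to show that $\chi$ factors through $\mathcal F$.

By the standard presentation of a fundamental module, this means that $\chi$ vanishes on
$$
w[f_i,f_{i'}]w'\ \ (|i-i'|>1),\qquad wf_i\ \ (i\ne0),\qquad wf_0^2,\qquad w[f_i,[f_i,f_{i\pm1}]]w'
$$
for all words $w,w'$. The first two conditions follow from Note \ref{coll}, since $\zeta$ has no poles inside $\cU$.

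For the last two, consider the following flats $Z$ of codimension two, for some lift $\iota$.
\begin{itemize}
\item $S=\{b,b'\}$ has contents $0,0$ and collides at $1$. Put $\ell_1=y_b-1$ and $\ell_2=y_{b'}-1$. Then $F_S=f_0^2|\varnothing\rangle/\ell_1\ell_2$.
\item $S=\{b,b',b''\}$ has contents $i,i,i\pm1$ and collides away from $1$. Put $\ell_1=y_b-y_{b''}$ and $\ell_2=y_{b'}-y_{b''}$. Then $f_S=[f_i,[f_i,f_{i\pm1}]]/\ell_1\ell_2$.
\end{itemize}
In both cases $Z$ lies on exactly three hypersurfaces, $\ell_1$, $\ell_2$ and $\ell_1-\ell_2$, with exponents $\hbar,\hbar,-2\hbar$. So $\cL$ extends across the open part $Z^\circ\times(\mathbb P^1\setminus3\text{ points})$ of the exceptional divisor, and its restriction there is an external product. The residue map to the cohomology of this open part kills the image of $H^N_c$.

By Note \ref{coll}, the residue of $\zeta$ is $\zeta_Z\wedge d\log(\ell_1/\ell_2)$. The form $\zeta_Z$ belongs to the space $\cT$ of $Z^\circ$. Its coefficients, in the basis given by lifts and orderings, are values of $\chi$ on $wf_0^2$ in the first case and on $w[f_i,[f_i,f_{i\pm1}]]w'$ in the second.

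The twisted cohomology of the second factor is the space of logarithmic $1$-forms modulo $d\log\big(\ell_1\ell_2/(\ell_1-\ell_2)^2\big)$. So the class of $d\log(\ell_1/\ell_2)$ is nonzero, and $[\zeta_Z]=0$. Lemma \ref{van} applied to $Z^\circ$ gives $\zeta_Z=0$. Every required value of $\chi$ occurs for some $Z$, and the theorem follows.
\end{proof}

\section{The mirror variety}\label{sD}
\subsection{}
Consider the equations (\ref{chain}) for a linear quiver, with all $z_c=1$, spaces $V_i$ of arbitrary dimensions, and no invertibility assumptions. A solution is stable and costable if and only if the following hold for all $i$:
\begin{enumerate}
\item[(S)] no nonzero $A_i$-invariant subspace lies in $\ker B_i\cap\ker q_i$;
\item[(S$^*$)] no proper $A_{i+1}$-invariant subspace contains $\mathrm{Im}\,B_i$ and $p_{i+1}$.
\end{enumerate}
The moduli space of such solutions is the open zastava space $Z^\gamma$ of based maps from $\mathbb P^1$ to a flag variety of type A, where $\gamma=(\dim V_i)$ \cite{FR}. It is smooth and irreducible of dimension $2|\gamma|$.

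Let $\pi$ be the map to the spectra of the $A_i$. Generic coordinates on $Z^\gamma$ are the eigenvalues $w_b$ of the $A_i$ and the residues $u_b$ of $q_i(w-A_i)^{-1}p_i$ at $w_b$. Write $i(b)$ for the vertex of $b$. The function
\begin{equation}\label{bdry}
F_\gamma=\prod_bu_b\prod_{b<b'}(w_b-w_{b'})^{C_{i(b),i(b')}}
\end{equation}
is regular and invertible on $Z^\gamma$ \cite{BDF}. We use a special case of Gaitsgory's theorem \cite{Ga}, in the form given in \cite[Section 1]{BDF}.

\begin{Proposition}[\cite{Ga,BDF}]\label{gai}
{\it Let all polynomials $K_i(w)$ equal $1$, except possibly one which equals $w-1$. Let $s\in\C\setminus\mathbb Q$. Consider the $D$-module on $Z^\gamma$ generated by
$$
F_\gamma^{\,s}\exp\sum_iq_iK_i(A_i)p_i .
$$
Its direct image under $\pi$ is concentrated in one degree, and is the minimal extension of its restriction to the open stratum.}
\end{Proposition}

\subsection{}
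Let $\mathcal C=(\C^\times)^N/G$, and let $\varpi:Y_z\to\mathcal C$ be the map to the spectra of the $A_c$.

\begin{Proposition}\label{fact}
{\it The family $Y\to\cZ$ is smooth of relative dimension $2N$. For irrational $\hbar$, the direct image under $\varpi$ of the connection $d+dW$ is the minimal extension of the rank one connection on $\cU/G$ given by $\cL$ twisted by the sign character. This holds for each $z\in\cZ$ and also in the family over $\cZ$.}
\end{Proposition}
\begin{proof}
\emph{Stability.} For solutions of (\ref{chain}) with all $V_c=\C^n$, the conditions (S) and (S$^*$) are equivalent to invertibility of all $B_c$. One direction is clear. The other is an argument from \cite{NT}. Suppose that $B_c$ is singular, and pair (\ref{chain}) with the kernel and the cokernel of $B_c$. We find that $q_c$ vanishes on $\ker B_c$, or that $p_{c+1}\in\mathrm{Im}\,B_c$. In the first case $\ker B_c$ violates (S). In the second case $\mathrm{Im}\,B_c$ violates (S$^*$).

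In particular the group acts freely, and $Y_z$ is an affine geometric quotient.

\emph{The open stratum.} Over $\cU$ we diagonalize the $A_c$. Then (\ref{chain}) says that $B_c$ is a Cauchy matrix multiplied on both sides by diagonal matrices. The fiber of $\varpi$ is a torus with coordinates $u_b$, the products of the $b$-th components of $q$ and $p$. Cauchy's determinant formula gives
\begin{equation}\label{cau}
\prod_c\det B_c=\pm z^{\binom n2}\prod_bu_b\ \frac{\prod_{c(b')=c(b),\,b'\ne b}(x_b-x_{b'})}{\prod_{c(b')\equiv c(b)+1}(x_{b'}-z_{c(b)}x_b)} .
\end{equation}

The polynomial part of $W$ is $\sum k_bu_b$, where $k_b=1-x_b$ for color $r$ and $k_b=1$ otherwise. So the twisted cohomology of the fiber is one-dimensional. It is spanned by $\bigwedge du_b/u_b$, on which $G$ acts by the sign character. Since
$$
\int e^{ku}u^{-\hbar}\,\frac{du}u=\mathrm{const}\cdot k^{\hbar},
$$
the integral of $e^W\bigwedge du_b/u_b$ over the fiber is a constant multiple of $\Phi$.

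\emph{Local structure.} Fix a point of $\mathcal C\times\cZ$. Form a graph whose vertices are the pairs $(c,x)$, with $x$ an eigenvalue of $A_c$ at this point, and join $(c,x)$ to $(c+1,z_cx)$. A cycle would give $z^k=1$ for some $1\le k\le n$. So all components of the graph are paths.

On an \'etale neighborhood, $V_c$ splits into $A_c$-invariant subspaces $V_{c,x}$. If $(c,x)$ and $(c+1,x')$ are not joined, the corresponding block of (\ref{chain}) is a Sylvester equation with disjoint spectra. It determines that block of $B_c$ uniquely. The remaining data are solutions of (\ref{chain}) for one linear quiver per path.

Condition (S) can be tested on eigenvectors $v$ of $A_c$ with $q_cv=0$. For such $v$, equation (\ref{chain}) shows that $B_cv$ lies in the block joined to that of $v$. So (S) holds if and only if it holds for every path. The dual argument applies to (S$^*$).

Label the vertices of each path by consecutive integers $i\equiv c$, giving the label $0$ to the vertex $(r,1)$ if it occurs. Multiplying $A_i$ by $z^{-j(i)}$ and $B_i$ by $z^{j(i+1)}$ removes $z$ from the equations. Thus, \'etale locally over $\mathcal C\times\cZ$, the family $Y$ is a product of open zastava spaces. This proves smoothness and the formula for the dimension.

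\emph{The potential.} The polynomial part of $W$ is a sum over the vertices of the graph. At a vertex $(r,x)$ with $x\ne1$, the operator $1-A$ is invertible. We remove it by the automorphism which multiplies $p$ and the incoming map $B$ on the left by $1-A$. In the same way we change the sign at $(r,1)$. The polynomial part then becomes a sum of potentials from Proposition \ref{gai}.

By (\ref{bdry}) and (\ref{cau}), the function $\prod\det B_c$ is the product of the functions $F_\gamma$ of the paths and an invertible function on the base. The other terms of $W$ come from the base.

Being a minimal extension is an \'etale local property. It is preserved by external products and by twisting with a rank one connection from the base. So Proposition \ref{gai} with $s=-\hbar$ applies.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{main}]
Direct image under the finite map $(\C^\times)^N\to\mathcal C$ commutes with minimal extension. Hence Proposition \ref{fact} gives
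$$
H^{2N+k}(Y_z,W)=\mathbb H^k\big((\C^\times)^N,\ \mathsf j_{!*}\cL[N]\big)^- .
$$
By Lemma \ref{van}, this vanishes for $k\ne0$. By the same lemma, $\mathbb H^0$ is exact on the subquotients of $\mathsf j_!\cL[N]$ and $\mathsf j_*\cL[N]$. So it takes the image of $\mathsf j_!\cL[N]\to\mathsf j_*\cL[N]$ to the image of $H^N_c\to H^N$. Therefore restriction to $\cU$, followed by integration over the fibers, is an isomorphism
$$
H^{2N}(Y_z,W)\cong\mathcal K .
$$
It respects the Gauss--Manin connections, because Proposition \ref{fact} holds in the family and the arrangement is locally trivial over $\cZ$.

By Theorems \ref{flat} and \ref{basis}, the bundle $\mathcal K$ has an algebraic basis $[\omega_\lambda]$ with
$$
\nabla_{z\partial_z}[\omega_\lambda]=\sum_\mu(Q_+)_{\lambda\mu}[\omega_\mu].
$$
The operator $Q$ is self-adjoint, and $\Stab_-$ is dual to $\Stab_+$. So $Q\,\Stab_-(\lambda)=\sum_\mu(Q_+)_{\lambda\mu}\Stab_-(\mu)$. Thus $\Stab_-(\lambda)\mapsto[\omega_\lambda]$ is the required isomorphism.
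\end{proof}

\section{Applications}\label{sE}
\subsection{}
Twisted homology of $\cU$ is dual to $H^N(\cU,\cL)$, so it maps onto the dual of $\mathcal K$. This gives:

\begin{Corollary}
{\it For very general parameters, the solutions of the equation $z\frac{d}{dz}\Psi=Q(z)\Psi$ are exactly the integrals
$$
\Psi=\sum_{\lambda\in\mathcal P}\Big(\int_\Gamma\Phi\,\omega_\lambda\Big)\Stab_+(\lambda)
$$
over flat families of twisted $N$-cycles $\Gamma$ in $\cU_z$.}
\end{Corollary}

At a critical point of $\Phi$ in the variables $x$, all the functions $\partial_\iota\log\Phi$ take the same value. So (\ref{key}) gives:

\begin{Corollary}
{\it If $x\in\cU_z$ is a critical point of $\Phi$, then
$$
Q_+(z)\,\omega(x)=(z\partial_z\log\Phi)(x)\;\omega(x).
$$}
\end{Corollary}

This is a Bethe ansatz of Gaudin type for $Q(z)$. For $r\ge2$ and $z=1$, the critical point equations become the Gaudin equations of $\widehat{\mathfrak{sl}}_r$. For $r=2$, compare the conjectural Bethe equations of \cite{FJM}. We do not prove here that this Bethe ansatz is complete.

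\subsection{}
Finally, let $r=1$ and $a_1=0$, so that $X=\mathrm{Hilb}^n(\C^2)$. The operator of quantum multiplication found in \cite{OP} is $Q(z)+n\hbar z/(1-z)$. The scalar term adds $-n\hbar\log(1-z)$ to $W$.

Put $U=(z-1)AB$ and $V=-AU$. Equation (\ref{chain}) says that $VU-zUV$ has rank one. It also gives $qp=\tr U$ and $qAp=-\tr V$. The terms of the potential that depend only on $z$ cancel, and Theorem \ref{main} takes the following form.

\begin{Corollary}
{\it For very general $t_1,t_2$, the quantum connection of $\mathrm{Hilb}^n(\C^2)$ over $\cZ$ is the Gauss--Manin connection of the family
$$
\{(U,V)\in GL(n)^2:\ \mathrm{rk}(VU-zUV)=1\}/PGL(n)
$$
of character varieties of the punctured torus, with the potential
$$
\tr U+\tr V-t_2\log\det U-t_1\log\det V .
$$}
\end{Corollary}

For example, for $n=2$ the weight forms are
$$
\omega_{(2)}=\mathrm{Sym}\Big(\frac{x_1}{x_1-1}\,\frac{x_2}{x_2-zx_1}\Big)\frac{dx_1dx_2}{x_1x_2},\qquad
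\omega_{(1,1)}=\mathrm{Sym}\Big(\frac{x_1}{x_1-1}\,\frac{zx_2}{zx_2-x_1}\Big)\frac{dx_1dx_2}{x_1x_2},
$$
where $\mathrm{Sym}$ is the sum over the two orderings of $x_1,x_2$.

\end{document}
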